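\documentclass[12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage[margin=1.3in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true, allcolors=blue]{hyperref}

\newcommand{\bC}{\mathbb{C}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\fd}{\mathfrak{d}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fri}{\mathfrak{i}}
\newcommand{\fj}{\mathfrak{j}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\fz}{\mathfrak{z}}
\newcommand{\tran}{\mathsf{T}}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Alt}{Alt}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Tr}{Tr}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
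\newtheorem{definition}[theorem]{Definition}

\title[Transitive theories of base norm spaces]{Transitive theories of base norm
spaces--discrete, continuous, and noncommutative}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We classify the tomographically local theories of finite dimensional base norm
spaces in which any two pure states of a system are related by a reversible
transformation. No continuity is assumed. Every such theory is the product of
complex quantum theory and a theory without entanglement. In particular its Bell
correlations are quantum, and a system whose base is a polytope is never
entangled. This settles a conjecture of Short in the case that all effects are
allowed. The main tool is a bound on separated orbits of finite groups acting on
tensor powers, which rests on the classification of finite simple groups.
\end{abstract}
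\maketitle

\section{Introduction}

Base norm spaces entered functional analysis through their duality with order
unit spaces \cite{Ellis}. They entered physics soon afterwards \cite{DL}, with
the base read as the set of states of a system. Since then a central problem has
been to say which bases are the state spaces of quantum mechanics. Alfsen and
Shultz gave an answer in terms of facial structure \cite{AS}. Recently Blecher
and Hay \cite{BH} introduced complex and noncommutative (nc) base norm spaces,
established their duality with operator systems, and pointed to generalized
probabilistic theories and entanglement as fields of application. In their work
the complex scalars and the matrix cones are part of the data. We show here that
both are forced on ordinary real base norm spaces, once these can be entangled
and have enough symmetry.

Two properties shared by classical and quantum probability are involved. The
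first is {\em tomographic locality}: the vector space of a composite system is
the tensor product of the spaces of its parts. The second is {\em transitivity}:
any two pure states of a system are related by a reversible transformation.
Short conjectured that a theory with these two properties must be a subtheory of
quantum theory. The conjecture is recorded by M\"uller \cite{Mu}, and a version
for a single composite system is Problem 42 in the list \cite{OQP}.

Both properties occur in Hardy's axioms \cite{Hardy} and in the reconstruction of
Masanes and M\"uller \cite{MM}, but there they are accompanied by a strong
postulate on faces. The closest earlier results that we know of assume instead
that the transformation groups are {\em connected}, and that the elementary bases
are Euclidean balls. Under these hypotheses interacting qubits must obey quantum
theory \cite{TMSM}, and balls of dimension other than three cannot interact
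\cite{MMPA,KM}. These proofs work in the Lie algebra, so they say nothing about
discrete groups. For those there are negative results about particular
composites, such as maximal tensor products of cubes \cite{GMCD} (see also
\cite{AR}). What happens when continuity is dropped is raised as an open problem
in \cite{MMAP}.

We assume nothing about the shape of the bases or the topology of the groups. Our
main result, Theorem \ref{main}, is that in a transitive, tomographically local
theory of finite dimensional base norm spaces, every system factors as
$$A = B(H_A)_{\rm sa} \otimes A^\flat .$$
Here $H_A$ is a complex Hilbert space, $A^\flat$ is a base norm space, and the
pure states of a composite of $A_1, \dots, A_n$ are exactly the tensors
\begin{equation} \label{form}
\psi \psi^* \otimes x_1 \otimes \cdots \otimes x_n ,
\end{equation}
with $\psi$ a unit vector in $H_{A_1} \otimes \cdots \otimes H_{A_n}$, and $x_j$
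a pure state of $A_j^\flat$. The factor $A^\flat$, which is never entangled with
anything, can be any base norm space with a transitive symmetry group. Thus
Short's conjecture needs this one correction, and with it the conjecture is true
for base norm spaces.

Working with base norm spaces means that every functional between $0$ and the
base function is an allowed effect, on composite systems too. Physicists call
this the {\em no-restriction hypothesis}. Our proof uses it essentially, and it
also uses arbitrarily many copies of a system. We do not settle the conjecture
for restricted sets of effects, nor for one composite system taken in isolation.

The paper is arranged as follows. Definitions and one elementary lemma occupy the
rest of this section. Section \ref{orb} is pure group theory. It shows that if a
finite group on $(\bC^d)^{\otimes n}$ contains the permutations of the factors,
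then a uniformly separated orbit of a symmetric unit vector has at most
$\exp(n^{O(\log n)})$ points. In Section \ref{disc} we use this to rule out
discrete interactions. When the groups are finite the pure states turn out to be
uniformly separated, so there are few of them. On the other hand one entangled
pure state would force doubly exponentially many. In Section \ref{cont} we show
that continuous interactions come from complex matrix algebras, split these off,
and deduce the classification. Section \ref{ex} contains examples which test the
hypotheses, one of them built from the Paulsen system.

We turn to notation. All vector spaces are finite dimensional. So a (real)
{\em base norm space} is a space $A$ with a closed, proper, generating cone $A_+$
and a strictly positive functional $e_A$, the {\em base function}. Elements of
the base $K_A = A_+ \cap e_A^{-1}(\{1\})$ are {\em states}, and extreme points of
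$K_A$ are {\em pure states}. The base norm is
$\| z \| = \inf \{ e_A(x+y) : z = x-y, \ x, y \in A_+ \}$, and its dual norm is
$\| \phi \| = \max_{K_A} |\phi|$. We write $A^{\bC}$ for the complexification, a
bar for complex conjugation of operators on $A^{\bC}$, and $G^\circ$ for the
identity component of a group $G$.

\begin{definition} \label{theory}
Let a collection of {\em elementary} real vector spaces be given, each with a
distinguished functional. A {\em system} is a nonempty finite list of these, with
repetitions allowed. We identify a system $A$ with the tensor product of its
entries, let $e_A$ be the product of their functionals, and write $AB$ for the
concatenation of two lists. A {\em theory} assigns to each system $A$ a cone
$A_+$ which makes it a base norm space with base function $e_A$, such that:
\begin{enumerate}
\item[(a)] reordering the entries of a list preserves the cones;
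\item[(b)] if $x \in A_+$ and $y \in B_+$ then $x \otimes y \in (AB)_+$;
\item[(c)] if $f \in A^*$ and $g \in B^*$ are positive then $f \otimes g$ is
positive on $AB$.
\end{enumerate}
A linear map $T$ between systems is {\em completely positive} (cp) if
$T \otimes I_C$ is positive for every system $C$. Let $G_A$ be the compact group
of invertible maps $T$ on $A$ such that $T$ and $T^{-1}$ are cp and
$e_A \circ T = e_A$. The theory is {\em transitive} if $G_A$ acts transitively on
the pure states of $A$, for every system $A$.
\end{definition}

Conditions (b) and (c) say that $K_{AB}$ lies between the minimal and maximal
tensor products of Namioka and Phelps \cite{NP}. A state of $AB$ is
{\em entangled} if it is not a convex combination of product states. A physical
theory may admit fewer reversible transformations than $G_A$. If these act
transitively then so does $G_A$, so nothing is lost by using the largest group.
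The {\em marginal} of $\omega \in K_{AB}$ on $A$ is
$\omega_A = (I \otimes e_B) \omega$. The facts in the next lemma are well known.

\begin{lemma} \label{basic}
Let $A$ and $B$ be systems of a theory, and let $\omega \in K_{AB}$.
\begin{enumerate}
\item[{\rm (1)}] If $y \in B_+$ and $g \in B^*$ is positive, then
$x \mapsto x \otimes y$ and $I \otimes g$ are cp. So if $T$ is cp on $AB$ then
its {\em slice} $x \mapsto (I \otimes g) T (x \otimes y)$ is cp on $A$.
\item[{\rm (2)}] If $\phi, f \in A^*$ and $|\phi| \leq f$ on $K_A$, then
$\| (\phi \otimes I) \omega \| \leq f(\omega_A)$. In particular
$\| \phi \otimes \psi \| \leq \| \phi \| \| \psi \|$ for $\psi \in B^*$.
\item[{\rm (3)}] If $\omega \in A' \otimes B$ for a subspace $A'$ of $A$, and
$\omega_A$ is an extreme point of $K_A \cap A'$, then
$\omega = \omega_A \otimes \omega_B$. Products of pure states are pure.
\end{enumerate}
\end{lemma}

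\begin{proof}
For (1) apply (b) and (c) to the pair $AC, B$, and recall that the cones are
closed. In (2), $(\phi \otimes I) \omega$ is the difference of the positive
elements $\frac12 ((f \pm \phi) \otimes I) \omega$. For (3) let
$0 \leq g \leq e_B$. Then $(I \otimes g) \omega$ and
$(I \otimes (e_B - g)) \omega$ are positive elements of $A'$ with sum $\omega_A$,
so they are multiples of $\omega_A$. Such $g$ span $B^*$, which gives the first
assertion. If $x$ and $y$ are pure, then any state occurring in a convex
decomposition of $x \otimes y$ has marginals $x$ and $y$, and so equals
$x \otimes y$.
\end{proof}

\section{Separated orbits of finite groups} \label{orb}

In this section we fix an integer $d \geq 2$ and a number $\delta \in (0,1]$, and
norms are Hilbert space norms. For $n \geq 2$ set
$$W = (\bC^d)^{\otimes n}, \qquad D = d^n, \qquad q = (n+1)^d .$$
The symmetric group $S_n$ acts on $W$ by permuting the factors, which we call
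{\em sites}. Its fixed vectors are called {\em symmetric}, and they form a space
of dimension at most $q$. A set is {\em separated} if distinct points of it are
at distance at least $\delta$. A quantity is {\em moderate} if it is at most
$\exp(C \log^2 n)$, where $C$ depends only on $d$ and $\delta$. Sums and products
of boundedly many moderate quantities are moderate.

An abelian group can have a separated orbit whose size is exponential in the
dimension, as any good binary linear code shows. The first lemma says that the
action of $S_n$ prevents this.

\begin{lemma} \label{abel}
There is a moderate $t \geq 1$ with the following property. Let $V \subset W$ be
an $S_n$-invariant subspace, and let $N$ be a finite abelian group of unitaries
on $V$ which is normalized by $S_n$. If $v \in V$ is a symmetric unit vector and
$Nv$ is separated, then $\log_2 |Nv| \leq t$.
\end{lemma}

\begin{proof}
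Write $V = \oplus_\chi V_\chi$ and $v = \sum_\chi v_\chi$, over the characters
$\chi$ of $N$ which occur in $V$. These characters are permuted by $S_n$.

Fix $\chi$. Every set $J$ of $d+1$ sites supports a nontrivial permutation fixing
$\chi$. Otherwise, for $0 \neq u \in V_\chi$, the images of $u$ under the
permutations of $J$ would lie in distinct eigenspaces, whereas the
antisymmetrizer over $J$ vanishes on $W$.

It follows by Bochert's argument (see \cite[Section 3.3]{DM}) that every set $J$
of $2d+1$ sites supports a $3$-cycle fixing $\chi$. Indeed let $J_0 \subset J$ be
maximal among the subsets which support no nontrivial permutation fixing $\chi$.
Then $|J_0| \leq d$, so $J \setminus J_0$ supports such a permutation $\sigma$.
Let $a$ be a site moved by $\sigma$. By maximality $J_0 \cup \{ a \}$ supports
another one, $\sigma'$, which must move $a$. The supports of $\sigma$ and
$\sigma'$ meet only in $a$, so their commutator is a $3$-cycle.

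Choose $k = k(d,\delta)$ with $4 (1 - \binom{2d+1}{3}^{-1})^k < \delta^2$. A
separated set of unit vectors in $\bC^m$ has at most $(3/\delta)^{2m}$ points, so
we may assume that $n \geq k(2d+1)$. Take $k$ disjoint sets of $2d+1$ sites, and
choose a $3$-cycle in each, uniformly and independently. A given $\chi$ is fixed
by none of them with probability less than $\delta^2/4$. Hence there are disjoint
$3$-cycles $\tau_1, \dots, \tau_k$ such that the set $X$ of characters fixed by
none of them satisfies $\sum_{\chi \in X} \| v_\chi \|^2 < \delta^2/4$.

Regard $N$ as a $\bZ S_n$-module. If $h \in (1 - \tau_1) \cdots (1 - \tau_k) N$
then $\chi(h) = 1$ for $\chi \notin X$. So $\| hv - v \| < \delta$, and $h$ lies
in the stabilizer $N_v$. Thus the module $M = N/N_v$ is annihilated by
$(1 - \tau_1) \cdots (1 - \tau_k)$. By conjugation the same holds for any $k$
disjoint $3$-cycles. Since $3$-cycles generate alternating groups, and
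$1 - \sigma \tau = (1 - \sigma) + \sigma (1 - \tau)$, we obtain
\begin{equation} \label{kill}
(1 - \sigma_1) \cdots (1 - \sigma_k) M = 0 , \qquad \sigma_j \in \Alt(J_j),
\end{equation}
for any disjoint sets of sites $J_1, \dots, J_k$.

Let $Y$ be a subgroup of $S_n$ which fixes each of $m \geq 3k$ given sites. Split
these sites into sets $J_1, \dots, J_k$ of size at least
$\lfloor m/k \rfloor \geq m/(2k)$. We claim that the groups of fixed points
satisfy
\begin{equation} \label{step}
\log |M^Y| \leq 2^k \max_j \, \log |M^{Y \times \Alt(J_j)}| .
\end{equation}
Let $M_0 = M^Y$, and let $M_j \subset M^Y$ be generated by the sets
$(1 - \sigma) M_{j-1}$ for $\sigma \in \Alt(J_j)$. Then $M_k = 0$ by
(\ref{kill}). The group $\Alt(J_j)$ has two generators $\sigma, \sigma'$. The map
$h \mapsto ((1 - \sigma) h, (1 - \sigma') h)$ takes $M_{j-1}$ into
$M_j \times M_j$, and its kernel lies in $M^{Y \times \Alt(J_j)}$. So
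$\log |M_{j-1}| \leq \log |M^{Y \times \Alt(J_j)}| + 2 \log |M_j|$, and
(\ref{step}) follows.

Start with the trivial group and apply (\ref{step}) repeatedly, each time to all
the sites not yet used. After $r \leq 2k \log n + 1$ steps fewer than $3k$ sites
remain. We then have $\log |M| \leq 2^{kr} \log |M^Y|$, where $Y$ is a product of
$r$ alternating groups on disjoint sets. The tensors fixed by an alternating
group are sums of symmetric and antisymmetric ones, so
$\dim W^Y \leq (2q)^r d^{3k}$, which is moderate. The bijection $h \mapsto hv$
from $M$ onto $Nv$ commutes with $S_n$, so it takes $M^Y$ to a separated set of
unit vectors in $W^Y$. Hence $\log |M^Y|$ is moderate, and so is $\log |M|$.
\end{proof}

\begin{lemma} \label{perf}
Let $L_1, \dots, L_c$ be mutually commuting, nontrivial, finite perfect groups of
unitaries on a subspace $V$ of $W$. Then $c \leq D^2$. If $v \in V$ is a unit
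vector and each $L_i v$ is separated, then at most $b = 4 \delta^{-2} \log_2 D$
of the $L_i$ fail to fix $v$.
\end{lemma}

\begin{proof}
An irreducible representation of $L_1 \times \cdots \times L_c$ is a tensor
product, whose nontrivial factors have dimension at least $2$. So at most
$\log_2 D$ of the $L_i$ act nontrivially on each irreducible summand of $V$. If
$P_i$ is the projection onto the vectors fixed by $L_i$, this says that
$\sum_i (I - P_i) \leq (\log_2 D) I$. Taking traces gives $c \leq D^2$. If
$g \in L_i$ moves $v$ then $\delta \leq \| gv - v \| \leq 2 \| v - P_i v \|$,
which gives the other assertion.
\end{proof}

We recall some facts about a finite group $\Gamma$ (see \cite[Section 31]{Asch}).
Its {\em Fitting subgroup} $F$ is its largest nilpotent normal subgroup. Its
{\em components} are its subnormal quasisimple subgroups, where quasisimple means
perfect and simple modulo the center. The components are permuted by conjugation,
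and they commute with each other and with $F$. If $E$ is their product, then $FE$
contains its centralizer in $\Gamma$. Also
$|\Aut(L)| \leq |L|^{\log_2 |L|}$ for any finite group $L$, since $L$ is
generated by at most $\log_2 |L|$ elements.

The classification of finite simple groups enters only through the following
consequence of it and of the Landazuri--Seitz bounds \cite{LS}. There is an
absolute constant $C$ such that if $L$ is a finite quasisimple subgroup of
$GL_m(\bC)$, then either $\log |L| \leq C \log^2 m$, or $L/Z(L)$ is an
alternating group of degree at least $8$. In the latter case $|Z(L)| \leq 2$ and
$|\Out(L)| \leq 2$. The use of $FE$ and of the classification to control linear
groups follows work on Jordan's theorem such as \cite{Col}. Green \cite{Green}
applied that work to a different question about transitive sets.

\begin{theorem} \label{orbit}
Let $G$ be a finite group of unitaries on $W$ which contains $S_n$, and let $v$
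be a symmetric unit vector. If $Gv$ is separated then $\log |Gv|$ is moderate.
\end{theorem}

\begin{proof}
With $t$ and $b$ as in the last two lemmas, set
$$s = (t + 2b) \log_2 D + 1 , \qquad \ell = q \lceil \log_2 D \rceil .$$
Both are moderate. We first pass to a convenient subgroup. If
$S_n \subset H \subset G$, decompose $W$ into $H$-irreducible subspaces $W_j$,
and set
$$\Phi(H) = \sum_j \, \dim (W_j^{S_n}) \, \log_2 \dim W_j .$$
This does not depend on the decomposition, and $0 \leq \Phi(H) \leq q \log_2 D$.
Choose $H$ to minimize $\log_2 [G:H] + s \Phi(H)$. Then
$\log_2 [G:H] \leq s \Phi(G)$ is moderate, so it is enough to bound $|Hv|$.

Let $V$ be the span of $Hv$, and let $\Gamma$ be the restriction of $H$ to $V$.
Decompose $V$ into irreducible subspaces $V_j$. The components $v_j$ of $v$ are
symmetric and nonzero, so there are at most $q$ of them.

{\em Claim.} Suppose that $N_0$ is normal in $N$ and that $N$ is normal in
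$\Gamma$. Suppose also that $N_0$ fixes $v$, is normalized by $S_n$, and has
fewer than $2^s$ conjugates in $\Gamma$. Then some $\ell$ conjugates of $N_0$
(not necessarily distinct) have trivial intersection.

Indeed let $H' \subset H$ be the preimage of the normalizer of $N_0$. It contains
$S_n$, and $[H:H'] < 2^s$. The space $U = V_j^{N_0}$ is $H'$-invariant and
contains the symmetric vector $v_j$. If $\dim U \leq \frac12 \dim V_j$ then
$\Phi(H') \leq \Phi(H) - 1$, contrary to the choice of $H$. So
$\dim U > \frac12 \dim V_j$. Since $N_0$ is normal in $N$, the space $U$ is a sum
of $N$-isotypic components of $V_j$. There are at most $D$ such components, and
$\Gamma$ permutes them transitively by Clifford's theorem. So a given one lies in
$gU$ for more than half of all $g \in \Gamma$. By a random choice there are
$\lceil \log_2 D \rceil$ translates $gU$ which together contain every one. The
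intersection of the corresponding conjugates of $N_0$ acts trivially on $V_j$.
Doing this for each $j$ proves the Claim.

Let $N$ be an abelian normal subgroup of $\Gamma$. By Lemma \ref{abel} we have
$[N:N_v] \leq 2^t$. So $N_v$ is the intersection of the kernels of at most $t$
characters occurring in $V$, and it has at most $D^t < 2^s$ conjugates. By the
Claim, $\log_2 |N| \leq t \ell$.

Next we bound the Fitting subgroup $F$ of $\Gamma$. Let $N$ be maximal among the
abelian normal subgroups of $\Gamma$ inside $F$, and let $R$ be its centralizer
in $F$. Then $Z(R) = N$. If $R$ had nilpotency class $m \geq 3$, then the
$(m-1)$st term of its lower central series would be abelian, normal in $\Gamma$,
and not central in $R$, contradicting maximality. So $[R,R] \subset N$. Choose at
most $\log_2 |N|$ irreducible constituents $\pi$ of $R$ on $V$ which are jointly
faithful on $N$. An element of $R$ which is scalar in each $\pi$ is central, so
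lies in $N$. As commutators are central, the character of $\pi$ vanishes off the
subgroup on which $\pi$ is scalar. So that subgroup has index
$(\dim \pi)^2 \leq D^2$. Thus $[R:N] \leq D^{2 t \ell}$. Since
$[F:R] \leq |\Aut(N)|$, we see that $\log |F|$ is moderate.

Let $L_1, \dots, L_c$ be the components of $\Gamma$, let $E$ be their product,
and let $E_0$ be the product of those which fix $v$. By Lemma \ref{perf}, $E_0$
omits at most $b$ components, and it has at most $D^{2b} < 2^s$ conjugates. The
Claim shows that $c \leq b \ell$.

We check that $\log |Lv|$ and $\log |\Out(L)|$ are moderate for each component
$L$. This is clear unless $L/Z(L) = \Alt(m)$ with $m \geq 8$. In that case, for a
set $T$ of five of the $m$ letters, let $L_T$ be the derived subgroup of the
preimage of $\Alt(T)$ in $L$. This group is perfect and maps onto $\Alt(T)$. For
disjoint $T$ and $T'$ we have $[L_T, L_{T'}] \subset Z(L)$, so these two perfect
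groups commute by the three subgroups lemma. Lemma \ref{perf} gives
$\lfloor m/5 \rfloor \leq D^2$. It also shows that a maximal disjoint family of
sets $T$ such that $L_T$ moves $v$ has at most $b$ members. Every $L_T$ supported
on the remaining letters fixes $v$. Hence $|Lv| \leq 2 m^{5b+4}$, as required.

It follows that $\log |Ev| \leq \sum_i \log |L_i v|$ is moderate. Finally, let
$\Gamma_0$ consist of the elements which centralize $F$, normalize each $L_i$,
and induce an inner automorphism on it. Then
$$[\Gamma : \Gamma_0] \leq |\Aut(F)| \cdot c! \cdot \prod_i |\Out(L_i)| ,$$
and the logarithm of this is moderate. An element of $\Gamma_0$ centralizes $FE$
after multiplication by an element of $E$. So $\Gamma_0 \subset FE$, and
$|Hv| \leq [\Gamma : \Gamma_0] \, |F| \, |Ev|$.
\end{proof}

{\bf Remark.} The power of $n$ in a polynomial bound for $\log |Gv|$ would have
to depend on $\delta$. To see this let $d = 2$, let $v$ have all coordinates
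equal, and let $G$ be generated by $S_n$ and the diagonal matrices $(-1)^p$, for
polynomials $p$ over $\mathbb{F}_2$ of degree at most $k$. Then $Gv$ is separated
for $\delta = 2^{-k/2}$, and $\log |Gv|$ has order $n^k$.

\section{Discrete interactions} \label{disc}

We now study the copies of one system. It is convenient to allow groups smaller
than those in Definition \ref{theory}.

\begin{definition}
A {\em tower} is a theory with a single elementary space $A$, together with
compact groups $G_n \subset GL(A^{\otimes n})$ as follows. The group $G_n$
preserves the base $K_n$ of $A^{\otimes n}$, acts transitively on its pure
states, and contains the permutations of the sites. Also
$G_n \otimes G_k \subset G_{n+k}$.
\end{definition}

Throughout this section we fix a tower. We write $d = \dim A$ and $e = e_A$, and
we let $\cP_n$ be the set of products of $n$ pure states of $A$. Each $G_n$
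preserves some inner product, a fact often used in this subject (see e.g.\
\cite{MMPA}). We need these inner products to be tensor powers of a single one.
For this we use St{\o}rmer's de Finetti theorem \cite{St}. It says that a
sequence of permutation invariant density matrices $\rho_n$ on
$(\bC^d)^{\otimes n}$ which is compatible under partial traces has the form
$\rho_n = \int Q^{\otimes n} \, d\mu(Q)$, for a probability measure $\mu$ on the
$d \times d$ density matrices.

\begin{lemma} \label{inner}
There is an inner product on $A$ whose $n$th tensor power is $G_n$-invariant for
every $n$.
\end{lemma}

\begin{proof}
Identify $A$ with $\bR^d$ using a basis of states. If $g \in G_n$ then the
columns of the matrix $g$ are states. By Lemma \ref{basic} (2) its entries are
bounded by $\kappa^n$, where $\kappa$ is the largest norm of a coordinate
functional on $A$. So $g$ and $g^{-1}$ have Euclidean operator norm at most
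$c^n$, where $c = \kappa d$. The matrix $Q_n = \int_{G_n} g^\tran g \, dg$
therefore satisfies $c^{-2n} I \leq Q_n \leq c^{2n} I$. It is {\em invariant}, by
which we mean that $g^\tran Q_n g = Q_n$ for $g \in G_n$.

Let $P$ be the rank one projection onto the antisymmetric tensors in
$A^{\otimes d}$. Given $m$, set $N = 2md$ and
$a_k = \Tr (Q_N (I \otimes P^{\otimes k}))$ for $0 \leq k \leq m$. Then
$a_m / a_0 \geq (c^4 d)^{-N}$. So for some $k < m$ we have
$a_{k+1}/a_k \geq \epsilon$, where $\epsilon = (c^4 d)^{-2d}$. For $n \leq md$
let $\rho_n$ be the partial trace of $a_k^{-1} Q_N (I \otimes P^{\otimes k})$
over all but the first $n$ sites. These are compatible density matrices. They are
invariant because $G_n \otimes I \subset G_N$. By permutation symmetry,
$\Tr (\rho_d P) = a_{k+1}/a_k \geq \epsilon$.

Letting $m \to \infty$ along a subsequence, we obtain an infinite sequence
$(\rho_n)$ with the same properties. Write
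$\rho_n = \int Q^{\otimes n} \, d\mu(Q)$. Since $\Tr (Q^{\otimes d} P) = \det Q$,
the support of $\mu$ contains an invertible matrix. For $g \in G_n$ and
$k \geq 0$, the invariance of $\rho_{n+k}$ gives
$$\int (g^\tran Q^{\otimes n} g - Q^{\otimes n}) \otimes Q^{\otimes k}
\, d\mu(Q) = 0 .$$
By the Stone--Weierstrass theorem, $g^\tran Q^{\otimes n} g = Q^{\otimes n}$ on
the support of $\mu$.

So there is a positive definite complex matrix $Q$ all of whose tensor powers are
invariant. The same is true of $\bar{Q}$. The geometric mean $X \# Y$ of positive
definite matrices is the unique positive definite solution $Z$ of
$Z X^{-1} Z = Y$, and it is symmetric in $X$ and $Y$ \cite[Chapter 4]{Bh}. It
thus commutes with congruences and tensor products. Hence $Q \# \bar{Q}$ is a
real positive definite matrix with invariant tensor powers.
\end{proof}

Fix such an inner product, scaled so that the pure states of $A$ are unit
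vectors, and write $\| \cdot \|_2$ for the resulting norm on each
$A^{\otimes n}$. By transitivity all pure states in $K_n$ are unit vectors. So
$\| \cdot \|_2$ is dominated by the base norm, and a state is pure if and only if
it is a unit vector.

The next lemma is where we need condition (c) for all functionals on a large
composite system. Gaussian estimates of tensor norms have been applied to base
norm spaces before, for example in \cite{ALPSW}.

\begin{lemma} \label{width}
Suppose that the pure states in $K_n$ are covered by $L_n$ sets of the form
$g \cP_n$ with $g \in G_n$, where $\log L_n \leq \exp(o(n))$. Then for every $n$,
all pure states in $K_n$ lie in $\cP_n$.
\end{lemma}

\begin{proof}
Let $\gamma$ be a standard Gaussian vector in $A^{\otimes n}$, viewed as a
functional, and let $w_n$ be the expectation of
$\| \gamma \|^2 = \max_{K_n} |\gamma|^2$. The Euclidean unit sphere of $A$ has a
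$\frac{1}{2n}$-net with at most $(5n)^d$ points. Changing one variable at a time,
we see that the maximum modulus of an $n$-linear form on unit vectors is at most
twice its maximum modulus on this net. So $\| \gamma \|$ is at most twice the
largest modulus of $L_n (5n)^{dn}$ standard Gaussian variables. By the usual
bound for such a maximum,
$$w_n \leq 16 \log (2 L_n (5n)^{dn}) \leq \exp(o(n)) .$$

Let $\omega \in K_{2k}$ be pure. Write
$\omega = \sum_i \lambda_i \, \xi_i \otimes \eta_i$, with $\lambda_i \geq 0$ and
with orthonormal bases $(\xi_i)$ and $(\eta_i)$ of $A^{\otimes k}$. Then
$\sum_i \lambda_i^2 = 1$. After reordering the sites, $\omega^{\otimes n}$ is the
state $\sum_J \lambda_J \, \xi_J \otimes \eta_J$ of
$A^{\otimes kn} \otimes A^{\otimes kn}$, where $J$ runs over the $n$-tuples of
indices. Let $\gamma = \sum_J g_J \xi_J$ and $\gamma' = \sum_J g_J \eta_J$, with
the same independent standard Gaussian variables $g_J$. By Lemma \ref{basic} (2),
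$$\sum_J \lambda_J \, g_J^2 = (\gamma \otimes \gamma') (\omega^{\otimes n})
\leq \| \gamma \| \, \| \gamma' \| .$$
Taking expectations gives $(\sum_i \lambda_i)^n \leq w_{kn}$ for all $n$. Hence
$\sum_i \lambda_i \leq 1$, so only one $\lambda_i$ is nonzero.

Now let $\omega \in K_{k+1}$ be pure. Apply the above to
$x^{\otimes (k-1)} \otimes \omega$, where $x$ is a pure state of $A$. It shows
that $\omega$ is the product of its marginals on the first site and on the other
$k$ sites. Both marginals must be pure, and the result follows by induction.
\end{proof}

\begin{lemma} \label{gap}
If $K_1$ is a polytope, then there is a $\delta > 0$ such that for all
$n \geq 2$, distinct pure states $\omega, \omega' \in K_n$ satisfy
$\| \omega - \omega' \|_2 \geq \delta$.
\end{lemma}

\begin{proof}
Fix a vertex $x$ of $K_1$, extend it to an orthonormal basis
$x, \xi_2, \dots, \xi_d$, and let $f = e - \langle x, \cdot \rangle$. Every other
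vertex $x'$ has $|\langle x, x' \rangle| < 1$, since $-x$ is not a state. So $f$
is positive, and on $K_1$ it vanishes only at $x$. By checking at the finitely
many vertices, we find $c > 0$ such that
$$|\langle x, \cdot \rangle| \leq e - cf \quad \text{and} \quad
|\langle \xi_j, \cdot \rangle| \leq f/c \quad \text{on } K_1 .$$

By transitivity we may assume that $\omega' = x^{\otimes n}$. By Lemma
\ref{basic} (3) the marginal of $\omega$ on some site, say the first, is not $x$.
Let $p > 0$ be the value of $f$ at this marginal. Write
$\omega = x \otimes z_1 + \sum_{j \geq 2} \xi_j \otimes z_j$. By Lemma
\ref{basic} (2) we have $\| z_1 \|_2 \leq 1 - cp$, and $\| z_j \|_2 \leq p/c$ for
$j \geq 2$. Therefore
$$1 = \| \omega \|_2^2 \leq 1 - cp + d p^2/c^2 ,$$
so that $p \geq c^3/d$. Hence
$\langle \omega, x^{\otimes n} \rangle \leq \| z_1 \|_2 \leq 1 - c^4/d$.
\end{proof}

We can now show that without continuous interaction there is no entanglement at
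all.

\begin{theorem} \label{rigid}
Suppose that $G_n^\circ = G_1^\circ \otimes \cdots \otimes G_1^\circ$ for every
$n$. Then all pure states in $K_n$ lie in $\cP_n$, for every $n$.
\end{theorem}

\begin{proof}
First suppose that every $G_n$ is finite. We may assume that $d \geq 2$. The pure
states in $K_n$ form the orbit of a symmetric vector $x^{\otimes n}$, and $K_1$
is a polytope. By Lemma \ref{gap} and Theorem \ref{orbit}, the logarithm of the
number of pure states is at most $\exp(C \log^2 n)$. So Lemma \ref{width}
applies.

In general let $\Pi$ be the average of the elements of $G_1^\circ$. Then
$\Pi^{\otimes n}$ is the average over $G_n^\circ$, so it commutes with $G_n$.
Consider the bases
$$K_n' = \Pi^{\otimes n} K_n = K_n \cap (\Pi A)^{\otimes n} .$$
They define a theory, since a positive functional on $(\Pi A)^{\otimes n}$
extends positively by composition with $\Pi^{\otimes n}$. Every extreme point of
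$K_n'$ is the image of a pure state. So by transitivity the extreme points are
exactly the images of the pure states, and they form one orbit. Thus $(K_n')$,
with the restrictions of the $G_n$, is a tower with finite groups. By the first
paragraph its pure states are products of vectors $\Pi x$, with $x$ pure. These
vectors $\Pi x$ all have the same Euclidean norm $r > 0$.

Let $Z_n$ be the centralizer of $G_n^\circ$ in $G_n$. We claim that $Z_n$
preserves $\cP_n$. Let $\omega = g (x_1 \otimes \cdots \otimes x_n)$, with
$g \in Z_n$ and $x_j$ pure. The map $I \otimes \Pi^{\otimes (n-1)}$ is an average
of elements of $G_n^\circ$, so
$$\omega' := (I \otimes \Pi^{\otimes (n-1)}) \, \omega
= g (x_1 \otimes \Pi x_2 \otimes \cdots \otimes \Pi x_n) .$$
Hence $\| \omega' \|_2 = r^{n-1}$. The marginal $y$ of $\omega'$ on the last
$n-1$ sites is the same as that of $\Pi^{\otimes n} \omega$. So by the last
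paragraph $y$ is an extreme point of $K_{n-1}'$, and $\| y \|_2 = r^{n-1}$. By
Lemma \ref{basic} (3) we have $\omega' = z \otimes y$, where $z$ is the marginal
of $\omega$ on the first site. Thus $\| z \|_2 = 1$, and $z$ is pure. The same
holds at every site. So $\omega \in \cP_n$, by Lemma \ref{basic} (3) again.

The pure states in $K_n$ are therefore covered by $L_n = [G_n : G_n^\circ Z_n]$
sets $g \cP_n$. The finite group $G_n / G_n^\circ Z_n$ embeds in
$\Out(G_n^\circ)$. The outer automorphism group of a compact connected Lie group
of rank $m$ embeds in $GL_m(\bZ)$, through the character lattice of a maximal
torus. By Minkowski's lemma a finite subgroup of $GL_m(\bZ)$ injects into
$GL_m(\bZ/3\bZ)$. Here $m \leq nd$, so $L_n \leq 3^{n^2 d^2}$, and Lemma
\ref{width} completes the proof.
\end{proof}

\section{Continuous interactions and the classification} \label{cont}

We now consider an arbitrary transitive theory. We say that it is {\em standard}
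if for each elementary $A$ there are a complex Hilbert space $H_A$, a base norm
space $A^\flat$ whose base automorphisms act transitively on its pure states, and
a linear identification $A = B(H_A)_{\rm sa} \otimes A^\flat$, such that the pure
states of every system $A_1 \cdots A_n$ are exactly the tensors (\ref{form}).
Either factor may be one dimensional. For a composite system we then let $H_A$ be
the tensor product of the $H_{A_j}$, and $A^\flat$ the minimal tensor product of
the $A_j^\flat$.

We first remove the classical variables. Let $Z_A$ be the span of the maps $T$ on
$A$ such that $T$ and $I - T$ are both cp. A theory is {\em reduced} if
$Z_A = \bR I$ for every system $A$.

\begin{lemma} \label{red}
If every reduced transitive theory is standard, then so is every transitive
theory.
\end{lemma}

\begin{proof}
The space $Z_A$ is a unital algebra, since $I - TT' = (I - T) + T(I - T')$. If
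$T \in Z_A$ then every pure state of $A$ is an eigenvector of $T$, and every pure
state of $AC$ is an eigenvector of $T \otimes I_C$. So $Z_A \cong \bR^k$ for some
$k$, and its idempotents are cp. Each pure state lies in the range of one minimal
idempotent, so $G_A$ permutes the minimal idempotents transitively. Taking slices
shows that $Z_{AB} \subset Z_A \otimes Z_B$, and the other inclusion is clear.

Choose a minimal idempotent $P_A$ for each elementary $A$. For a composite system
let $P_A$ be the tensor product of these, which is again minimal. The spaces
$P_A A$ with cones $P_A A_+$ form a theory, since positive functionals extend by
composition with $P_A$. This theory is transitive, because an element of $G_A$
which takes one pure state in $P_A A$ to another commutes with $P_A$.

For each elementary $A$ choose $g_1, \dots, g_k \in G_A$ which conjugate $P_A$ to
the $k$ minimal idempotents. They identify $A$ with $\bR^k \otimes P_A A$. The
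cone of any system $A = A_1 \cdots A_n$ is the direct sum of the cones
$(g_{j_1} \otimes \cdots \otimes g_{j_n}) P_A A_+$. It follows that if $T$ and
$I - T$ are cp on $P_A A$ in the new theory, then $T P_A$ and
$I - T P_A = (I - T) P_A + (I - P_A)$ are cp in the old one. So $T$ is scalar,
and the new theory is reduced. It also follows that if the new theory is standard
then so is the old one, with $A^\flat$ the direct sum of $k$ copies of
$(P_A A)^\flat$.
\end{proof}

In the next three lemmas the theory is transitive and reduced. Let $\fd_A$ be the
set of $a \in \End(A)$ such that $\exp(ta)$ is cp for all real $t$. This is the
Lie algebra of the closed group of cp maps with cp inverse. The Lie algebra of
$G_A$ is $\fg_A = \{ a \in \fd_A : e_A \circ a = 0 \}$. We will use two
consequences of transitivity. The set of pure states is compact. Also, any
bounded group of automorphisms of $A_+$ which contains $G_A$ preserves $e_A$.
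Indeed the average of $e_A$ over the closure of this group is nonzero, invariant,
and constant on the pure states.

\begin{lemma} \label{reductive}
We have $\fd_A = \fz_A \oplus \fs_A$, where $\fs_A$ is a semisimple ideal and the
center $\fz_A$ lies in $\bR I + \fg_A$.
\end{lemma}

\begin{proof}
Let $\fz$ be any abelian subalgebra of $\fd_A$ which is normalized by $G_A$. For
a linear functional $\lambda$ on $\fz$, let $A_\lambda$ be the space of $x \in A$
such that $\{ \exp(z - \lambda(z) I) x : z \in \fz \}$ is bounded. These spaces
are independent and $\fz$-invariant, and $G_A$ permutes them.

Let $z \in \fz$ and let $x$ be pure. The normalizations of $\exp(tz) x$ are pure,
and so is any limit point $x'$ of them as $t \to \infty$. By the Jordan form of
$z$, there is a real $\alpha$ such that $\exp(t(z - \alpha I)) x'$ is bounded for
$t \in \bR$. The vectors with this last property form a $\fz$-invariant subspace.
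So we may repeat the argument with each member of a basis of $\fz$ in turn, and
obtain a pure state in some $A_\lambda$. By transitivity every pure state lies in
some $A_\lambda$. Thus $A = \oplus_\lambda A_\lambda$, and $G_A$ permutes the
nonzero summands transitively.

Choose $z$ on which the functionals of these summands take distinct values, the
largest being $\lambda(z)$. Then the projection onto $A_\lambda$ is a limit point
of $\exp(t(z - \lambda(z) I))$ as $t \to \infty$, so it is cp. By conjugation the
other projections are cp too, so they all lie in $Z_A = \bR I$. Hence
$A = A_\lambda$. The maps $\exp(z - \lambda(z) I)$, for $z \in \fz$, now form a
bounded group normalized by $G_A$, and so they preserve $e_A$. That is,
$z - \lambda(z) I \in \fg_A$. In particular $\fz$ contains no nonzero nilpotent
operator.

If $\mathfrak{r}$ is the radical of a linear Lie algebra $\fd_A$, then the ideal
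$[\fd_A, \mathfrak{r}]$ consists of nilpotent operators
\cite[Chapter I, \S 5.3]{Bou}. Its center is zero by the above, so the ideal is
zero by Engel's theorem. Thus $\mathfrak{r}$ is the center $\fz_A$, and we finish
by taking $\fz = \fz_A$.
\end{proof}

Let $\fri$ and $\fj$ be simple ideals of $\fs_A^{\bC}$ and $\fs_B^{\bC}$
respectively. We call them {\em linked} if
$\fri \otimes \fj \subset \fd_{AB}^{\bC}$. The first paragraph of the next proof
is a general form of the first order constraint found for balls in
\cite{TMSM,MMPA}.

\begin{lemma} \label{dec}
For all systems $A$ and $B$ we have
$$\fd_{AB}^{\bC} = \fd_A^{\bC} \otimes I + I \otimes \fd_B^{\bC}
+ \sum \fri \otimes \fj ,$$
where the sum is over the linked pairs.
\end{lemma}

\begin{proof}
Let $X \in \fd_{AB}$, let $y \in B_+$, and let $g \in B^*$ be positive with
$g(y) = 1$. The corresponding slice $T_t$ of $\exp(tX)$ is cp, and
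$T_t = I + ta + O(t^2)$, where $a$ is the slice of $X$. So
$\exp(ta) = \lim_n (T_{t/n})^n$ is cp for all real $t$. The functionals
$S \mapsto g(Sy)$ span the dual of $\End(B)$, so $X \in \fd_A \otimes \End(B)$.
By symmetry, $\fd_{AB} \subset \fd_A \otimes \fd_B$.

Clearly $\fd_{AB}$ contains $\fd_A \otimes I + I \otimes \fd_B$, so it is a
module over $\fs_A \oplus \fs_B$. Hence it is the sum of its intersections with
$\fz_A \otimes \fd_B$, $\fd_A \otimes \fz_B$ and $\fs_A \otimes \fs_B$. By Lemma
\ref{reductive}, an element of the first intersection is $I \otimes b + X$, with
$b \in \fd_B$ and $X \in \fd_{AB} \cap (\fg_A \otimes \fd_B)$. Then
$(e_A \otimes I) \exp(tX) = e_A \otimes I$. So if $x \in K_A$ and
$0 \leq f \leq e_A$, the slice $T : y \mapsto (f \otimes I) \exp(tX)(x \otimes y)$
is such that $T$ and $I - T$ are cp. As the theory is reduced, $T$ is scalar.
Therefore $X \in \fd_A \otimes I$. The second intersection is treated in the same
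way. Finally $\fs_A^{\bC} \otimes \fs_B^{\bC}$ is the direct sum of the pairwise
inequivalent irreducible modules $\fri \otimes \fj$, so any submodule is the sum
of some of them.
\end{proof}

Fix a system $C$ and a simple ideal $\fj$ of $\fs_C^{\bC}$. For every system $A$
define
$$\cM_{\fj}^A = \{ a \in \End(A^{\bC}) :
a \otimes \fj \subset \fd_{AC}^{\bC} \} .$$
By Lemma \ref{dec} this is the sum of $\bC I$ and the simple ideals of
$\fs_A^{\bC}$ which are linked to $\fj$. The idea that Lie brackets on a
composite system produce an associative product on its parts goes back to Grgin
and Petersen \cite{GP}.

\begin{lemma} \label{alg}
With the notation above:
\begin{enumerate}
\item[{\rm (1)}] $\cM_{\fj}^A$ is an algebra isomorphic to some $M_n(\bC)$. If
$n \geq 2$ then its traceless part is a simple ideal of $\fs_A^{\bC}$, which is
different from its complex conjugate.
\item[{\rm (2)}] $\cM_{\fj}^{AB} = \cM_{\fj}^A \otimes \cM_{\fj}^B$.
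\item[{\rm (3)}] If $\cM_{\fj}^B = \cM_{\fj'}^B \neq \bC I$ for one system $B$,
then $\cM_{\fj}^A = \cM_{\fj'}^A$ for every system $A$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Write $\cM = \cM_{\fj}^A$. Since $\fj = [\fj, \fj]$, the identity
$[a \otimes b, a \otimes b'] = a^2 \otimes [b, b']$ shows that $\cM$ is closed
under squares. It is closed under commutators too, so it is an algebra.

Let $\fri \subset \cM$ be a simple ideal of $\fs_A^{\bC}$. A product of elements
of $\fri$ lies in $\cM$ and commutes with the other simple ideals. So
$\bC I + \fri$ is an algebra. A proper nonzero two-sided ideal in it is a Lie
ideal not containing $I$, so it would equal $\fri$. Then $\Tr (aa') = 0$ for all
$a, a' \in \fri$, which contradicts Cartan's criterion. So $\bC I + \fri$ is a
full matrix algebra. If $\cM$ contained a second simple ideal $\fri'$, then it
would contain the tensor product of the commuting matrix algebras $\bC I + \fri$
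and $\bC I + \fri'$. This is impossible because $[\fri, [\fri', \cM]] = 0$.

If $\bar{\fri} = \fri$ then $\cM \cap \End(A)$ is a subspace of $\fd_A$ which is
a central simple real algebra of dimension greater than $1$. So it contains some
$a \neq 0$ with $a^2 = 0$ or $a^2 = -I$. In the first case $I + ta$ is positive
for all real $t$, and in the second $\exp(\pi a) = -I$ is positive. Neither can
happen for a proper generating cone.

(2) The algebra $\cM_{\fj}^{AB}$ contains $\cM_{\fj}^A \otimes I$ and
$I \otimes \cM_{\fj}^B$, which gives one inclusion. For the other, note that
$\fd_{ABC}$ is contained in $\fd_{AC} \otimes \End(B)$ and in
$\End(A) \otimes \fd_{BC}$, after reordering.

(3) By (2), the algebras $\cM_{\fj}^{AB}$ and $\cM_{\fj'}^{AB}$ share a nonscalar
element. So they are equal by (1). Now use (2) again.
\end{proof}

\begin{theorem} \label{main}
A theory is transitive if and only if it is standard.
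\end{theorem}

\begin{proof}
In a standard theory the unitary conjugations on $B(H_A)_{\rm sa}$, and the base
automorphisms of the elementary factors of $A^\flat$, belong to $G_A$. They act
transitively on the pure states. For the converse, let a transitive theory be
given. By Lemma \ref{red} we may assume that it is reduced.

Call a family $(\cM_{\fj}^A)_A$ a {\em species} if its members are not all
$\bC I$. By Lemma \ref{alg}, the algebras of distinct species commute on each
system, only finitely many of them are nontrivial there, and complex conjugation
permutes the species without fixed points. Choose one species from each conjugate
pair, and call the chosen ones $(\cM_i^A)_A$, for $i$ in an index set
$\mathcal{I}$.

Let $A$ be elementary. The group $G_A$ normalizes $\cM_i^A$, because
$G_A \otimes I$ normalizes $\fd_{AC}$. As $G_A$ is compact, we may identify
$\cM_i^A$ with $B(H_i^A)$, for a Hilbert space $H_i^A$, in such a way that $G_A$
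acts by unitary conjugations. For a composite system let $H_i^A$ be the tensor
product of the spaces of its entries, which is consistent by Lemma \ref{alg} (2).
For any system $A$ set $R_A = \bigotimes_i B(H_i^A)_{\rm sa}$. Let
$u \in \cM_i^A$ act on $R_A^{\bC}$ by left multiplication, and let $\bar{u}$ act
by right multiplication by $u^*$. This identifies the real part of the algebra
generated by all the $\cM_i^A$ and their conjugates with $\End(R_A)$. So
$$A = R_A \otimes A^\flat$$
for a real vector space $A^\flat$, and we may take
$(AB)^\flat = A^\flat \otimes B^\flat$.

If $u = \exp(a)$ with $a \in \cM_i^A$, then the map $\Ad u : z \mapsto u z u^*$
is $\exp(a + \bar{a})$, so it is cp with cp inverse. Every $g \in G_A$ normalizes
each $\cM_i^A$, and so has the form $(\bigotimes_i \Ad u_i) \otimes g^\flat$. If
$A$ is elementary we can take the $u_i$ unitary. Then $G_A$ and the unitary
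conjugations generate a bounded group, which must preserve $e_A$. Hence
$e_A = \Tr \otimes \, e_A^\flat$ for a functional $e_A^\flat$ on $A^\flat$. This
formula passes to composite systems, and it forces the $u_i$ to be multiples of
unitaries there too. So for every system $A$,
$$G_A = \Big( \prod_i PU(H_i^A) \Big) \times G_A^\flat , \qquad
G_A^\flat = \{ g^\flat : I \otimes g^\flat \in G_A \} .$$

The union of the extreme rays of $A_+$ is closed. It is preserved by $\Ad u$ for
invertible $u \in \cM_i^A$, hence for all $u \in \cM_i^A$. Given a pure state, we
can choose rank one projections $p_i$ such that $\bigotimes_i \Ad p_i$ does not
annihilate it. So there is a pure state of the form
$(\bigotimes_i p_i) \otimes x$. By transitivity, the pure states of $A$ are
exactly the tensors
\begin{equation} \label{pure}
\Big( \bigotimes_i \psi_i \psi_i^* \Big) \otimes x' , \qquad
\psi_i \in H_i^A \text{ unit vectors}, \quad x' \in G_A^\flat \, x .
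\end{equation}

Next we show that $\mathcal{I}$ has at most one element. Otherwise, by forming a
composite, we find a system $A$ for which two of the spaces $H_i^A$ have
dimension greater than $1$. The system $AA$ has a pure state (\ref{pure}) in
which every $\psi_i \in H_i^A \otimes H_i^A$ is maximally entangled. If $h$ is a
positive operator on $\bigotimes_i H_i^A$, then
$\Tr(h \, \cdot) \otimes e_A^\flat$ is a positive functional on $A$. Apply it to
the second copy of $A$ in our state. The result lies in $A_+$, and applying
$I \otimes e_A^\flat$ to it gives a positive multiple of the transpose of $h$. By
(\ref{pure}), every positive operator on $\bigotimes_i H_i^A$ would then be a sum
of products of positive operators. This fails for the projection onto an
entangled vector. So we may drop the index $i$, taking $H_A = \bC$ if there is no
species.

Give $A^\flat$ the base ${\rm co}(G_A^\flat \, x)$, whose pure states are the
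points of this orbit. The spaces $A^\flat$ form a theory. Indeed (a) and (b) are
clear, and (c) holds because $\Tr \otimes f$ is positive on $A$ whenever $f$ is
positive on $A^\flat$. It remains to show that in this theory the pure states of
a composite are products.

Let $X = I \otimes X^\flat$, where $X^\flat$ is in the Lie algebra of
$G_{AB}^\flat$. Then $X$ commutes with $\fri \otimes I$ for every simple ideal
$\fri$ of $\fs_A^{\bC}$ that is linked to something, since such an ideal lies in
$B(H_A)$ or in its conjugate. By Lemma \ref{dec} it follows that
$X = a \otimes I + I \otimes b$, with $a \in \fd_A$ and $b \in \fd_B$. Since
$e_{AB} \circ X = 0$, we may adjust by scalars so that $a \in \fg_A$ and
$b \in \fg_B$. Also $a$ commutes with $\End(R_A)$, and $b$ commutes with
$\End(R_B)$, because $X$ does. Thus
\begin{equation} \label{local}
(G_{AB}^\flat)^\circ = (G_A^\flat)^\circ \otimes (G_B^\flat)^\circ .
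\end{equation}

Finally fix $A$ and $B$, let $S = AB$, and let $S^n$ be the composite of $n$
copies of $S$. The spaces $(S^n)^\flat$ and the groups $G_{S^n}^\flat$ form a
tower. By (\ref{local}) and Theorem \ref{rigid}, its pure states are products.
Let $\omega$, $x$ and $y$ be pure states of $(AB)^\flat$, $A^\flat$ and $B^\flat$
respectively. Form a pure state of $(SS)^\flat$ by placing $\omega$ on the first
copy of $A$ and the second copy of $B$, and placing $x$ and $y$ on the two
remaining factors. This state is a product over the two copies of $S$, so
$\omega$ is a product of pure states. By induction the pure states of
$(A_1 \cdots A_n)^\flat$ are the products of pure states, and (\ref{pure})
becomes (\ref{form}).
\end{proof}

\begin{cor} \label{bell}
In a transitive theory, the joint outcome probabilities of local measurements on
any state of $A_1 \cdots A_n$ can be realized by local quantum measurements on a
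finite dimensional quantum state. In particular they obey Tsirelson's bound.
\end{cor}

\begin{proof}
A measurement on $A_j$ is a finite family of positive functionals $f$ with sum
$e_{A_j}$. For a state $x_j$ of $A_j^\flat$, the functionals
$f(\cdot \otimes x_j)$ form a quantum measurement on $H_{A_j}$. This proves the
result for the states (\ref{form}). A general state is a finite convex
combination of these, and the parties can share the index of the term as a
classical variable.
\end{proof}

\begin{cor} \label{poly}
Let $A$ be a system of a transitive theory, and suppose that $AB$ has an
entangled state for some $B$. Then $\dim H_A \geq 2$, and $G_A$ contains
$PU(H_A)$. In particular $K_A$ is not a polytope. If $K_A$ is not a minimal
tensor product of two nontrivial compact convex sets, then it is the set of
density matrices on $H_A$.
\end{cor}

\begin{proof}
If $\dim H_A = 1$ then every pure state of $AB$ is a product, by (\ref{form}).
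The rest is immediate from Theorem \ref{main}.
\end{proof}

\begin{cor}
Suppose that in a transitive theory, each elementary $A$ has a state in the
interior of $A_+$ which is the marginal of a pure state of some $AB$. Then the
states of every system $A_1 \cdots A_n$ are exactly the density matrices on
$H_{A_1} \otimes \cdots \otimes H_{A_n}$.
\end{cor}

\begin{proof}
Such a marginal is $\rho \otimes x$ with $x$ a pure state of $A^\flat$. It is an
interior point only if $\dim A^\flat = 1$.
\end{proof}

{\bf Remark.} In the language of \cite{BH}, let $V$ be the complex base norm
space whose selfadjoint part is $A^\flat$, and let $n = \dim H_A$. It is shown in
\cite[Section 5.2]{BH} that ${\rm Max}(V)$ is a nc base norm space. Its $n$th
matrix cone is generated by the tensors $\psi \psi^* \otimes x$ with
$x \in K_{A^\flat}$. So Theorem \ref{main} says that $A$ is the $n$th matrix
level of this nc base norm space, with base function
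$\Tr \circ \, (e_A^\flat)^{(n)}$.

\section{Some examples} \label{ex}

\subsection{The Paulsen system}

Reversible creation of entanglement does not by itself produce a matrix factor,
so transitivity cannot be omitted from Corollary \ref{poly}. Let
$V \subset B(H)$ be a two dimensional complex operator space, and let
$\cS_V \subset M_2(B(H))$ be its Paulsen system. Let $A$ be the selfadjoint part
of the dual of $\cS_V$. Order $A^{\otimes n}$ by the positive functionals on the
spatial tensor power of $\cS_V$. This defines a theory.

Let $p = I \oplus 0 \in \cS_V$ and $u = I - 2 p \otimes p$. Since
$p \cS_V + \cS_V p \subset \cS_V$, conjugation by $u$ preserves
$\cS_V \otimes \cS_V$, and its adjoint lies in $G_{AA}$. Choose contractions
$\bC \to V \to \bC$ whose composition is the identity. By Paulsen's lemma
\cite[Lemma 8.1]{Pa} they induce unital completely positive maps
$M_2 \to \cS_V \to M_2$. The tensor squares of these maps intertwine conjugation
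by $u$ with the controlled sign gate on two qubits. So an element of $G_{AA}$
takes a product state to an entangled one. However $\dim A = 6$, so $A$ has no
tensor factor $B(H_A)_{\rm sa}$ with $\dim H_A \geq 2$.

\subsection{Other examples}

Any Hilbert spaces $H_A$, and any base norm spaces $A^\flat$ whose base
automorphisms act transitively on the pure states, define a standard theory by
(\ref{form}). Condition (c) holds because $f(\cdot \otimes x)$ is a positive
functional on $B(H_A)_{\rm sa}$ whenever $f \geq 0$ and $x$ is a state. So
Theorem \ref{main} is a complete classification, and the factor $A^\flat$ cannot
be removed from it.

The convex hulls of the stabilizer states of $n$ qubits are polytopes on whose
vertices the Clifford groups act transitively, and some of these vertices are
entangled. They satisfy (a) and (b) of Definition \ref{theory}, but they satisfy
(c) only for a restricted set of functionals. So the conclusion of Theorem
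\ref{main} fails if the effects are restricted. Of course this example is still a
subtheory of quantum theory. We do not know whether Corollary \ref{bell} holds
for all transitive theories with restricted effects.

Finally, the conclusion of Theorem \ref{main} fails for a single composite. Put
the standard symplectic forms on $\bC^2$ and $\bC^4$. Their product $\beta$ is a
symmetric form on $\bC^2 \otimes \bC^4$, for which every product vector is
isotropic. Let $K$ be the convex hull of the states $\psi \psi^*$ with
$\beta(\psi, \psi) = 0$. Then $K$ lies between the minimal and maximal tensor
products of the two quantum state spaces. The unitaries of determinant one
preserving $\beta$ form a copy of $SO(8)$, which acts transitively on the pure
states in $K$. This group contains the products of compact symplectic
transformations of the factors, and these act transitively on the pure product
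states. The isotropic lines form a variety of dimension $6$, and the product
lines one of dimension $4$. So $K$ has entangled states, but it does not contain
all density matrices. By Theorem \ref{main} it is not the composite of these two
systems in any transitive theory.

\end{document}
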